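# Monoidal Categorification without R-Matrices and Quantum Twisted Q-Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that rigidity can replace R-matrices in the monoidal categorification of quantum cluster algebras. The resulting criterion applies to skew-symmetrizable exchange matrices, and its hypotheses on objects concern a single seed. We deduce that perverse coherent sheaves on a twisted affine Grassmannian categorify the cluster algebra of the quantum twisted $Q$-system. We also extend the theorem of Kang, Kashiwara, Kim and Oh on cluster monomials to quiver Hecke algebras of all symmetrizable types. Quantum Laurent positivity follows in both settings.

*Key words:* twisted $Q$-systems; quantum cluster algebras; monoidal categorification; affine Grassmannian; quiver Hecke algebras

## 1 Introduction

### 1.1 Overview

The characters of Kirillov–Reshetikhin modules over a twisted current algebra satisfy the twisted $Q$-system. Outside type $A_{2r}^{(2)}$, Williams [Wi] realized this system by mutations in a cluster algebra, which Di Francesco and Kedem quantized [DFK]. Lin [Lin] showed that the quantum system computes the graded multiplicities in twisted fusion products. This raises the question whether the quantum cluster algebra is itself the Grothendieck ring of a natural category, with the cluster monomials among the simple objects. Such a category is a monoidal categorification in the sense of Hernandez and Leclerc [HL].

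For the untwisted $Q$-system of type $A$, Cautis and Williams [CW] showed that perverse coherent sheaves on the affine Grassmannian of $GL_n$ form such a category. They conjectured the same for other split groups, and Dumanski [Du] constructed the expected exact triples in the simply-laced types.

The method of [CW] is that of Kang, Kashiwara, Kim and Oh [KKKO2], who treated quiver Hecke algebras of symmetric type. It needs renormalized R-matrices for all the objects produced by mutation, and obtains them by translating a spectral parameter. A twisted affine Grassmannian sits at a ramification point, which cannot be translated. Correspondingly, the twisted exchange matrices are skew-symmetrizable but not skew-symmetric.

The same difficulty arises for quiver Hecke algebras of non-symmetric type. There, cluster monomials belong to the dual canonical basis by Qin [Qin] and McNamara [Mc], but that basis differs from the basis of simple modules. Kashiwara, Kim, Oh and Park [KKOP4] proved Laurent positivity of simple modules in the seeds attached to reduced words. To our knowledge, the simplicity of all cluster monomials has remained open.

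Our goal is to remove R-matrices from the mutation argument, and thereby to settle both problems.

### 1.2 Main results

Let $\mathcal U$ be an upper quantum cluster algebra over $\mathbb A=\mathbb Z[v^{\pm1}]$, with frozen variables inverted. If $m$ is a cluster monomial, each $u\in\mathcal U$ is a finite sum of eigenvectors for conjugation by $m$, and the eigenvalues are powers of $v$. We call the component with the largest exponent the *top part* of $u$ with respect to $m$. The remaining terminology is recalled in Section 2.

**Theorem 1.1.** *Let $\mathcal C$ be a graded rigid monoidal abelian category of finite length with $K_0(\mathcal C)=\mathcal U$, in which the classes of simple objects are homogeneous. Let $M\mapsto M^\vee$ be one of its two duality functors. Suppose that the initial cluster variables $x_j$ are classes of objects $X_j$, which are invertible for frozen $j$, and that for each exchangeable $j$:*

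*(a) for every simple object $S$, the length of $X_j^{n}*S$ is bounded as $n\to\infty$;*

*(b) with respect to some monomial in the initial cluster, the top part of $[X_j^\vee]$ is $x_j^{-1}$.*

*Then every quantum cluster monomial is the class of a real simple object. Moreover, the class of every object has coefficients in $\mathbb Z_{\ge0}[v^{\pm1}]$ when expanded in any cluster.*

In particular, each exchange relation comes from a short exact sequence. Condition (a) is automatic when the monomials in the initial cluster are simple.

Next, let $\mathbf G$ be a simply connected simple group of simply-laced type $X_m\ne A_{2r}$, with a diagram automorphism $\sigma$ of order $\kappa$. Let $C=(C_{ij})_{i,j\in I}$ be the Cartan matrix of $\mathbf G^\sigma$. We let $\sigma$ act on loops by also rescaling $t$ by a primitive $\kappa$-th root of unity, and put
$$\mathcal G^+=\mathbf G(\mathbb C[[t]])^\sigma,\qquad \mathrm{Gr}=\mathbf G_{\rm ad}(\mathbb C((t)))^\sigma/\mathbf G_{\rm ad}(\mathbb C[[t]])^\sigma .$$
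The $\mathcal G^+$-orbits $\mathrm{Gr}^\lambda$ are indexed by the dominant weights of $\mathbf G^\sigma$. Let $\mathcal P$ be the category of perverse coherent sheaves on $\mathrm{Gr}$ that are equivariant for $\mathcal G^+$ and for a finite cover of loop rotation.

**Theorem 1.2.** *The ring $K_0(\mathcal P)$ is the quantum cluster algebra of the $X_m^{(\kappa)}$ $Q$-system, with exchange matrix*
$$B=\begin{pmatrix}0&-C\\ C&0\end{pmatrix},$$
*and it coincides with the upper quantum cluster algebra. The variable $Q_{i,k}$ is the class of a shift of $\mathcal O_{\overline{\mathrm{Gr}}^{\omega_i}}(k)$. Every quantum cluster monomial is the class of a real simple object of $\mathcal P$.*

Finally, fix a symmetrizable Cartan datum, a quiver Hecke algebra of that type over any field, and a Weyl group element $w$. Let $\mathscr C_w$ be the category of graded modules that categorifies the quantum unipotent coordinate ring $A_q(\mathfrak n(w))$ [KKOP1]. This ring is a quantum cluster algebra by Goodearl and Yakimov [GY].

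**Theorem 1.3.** *Every quantum cluster monomial of $A_q(\mathfrak n(w))$ is, up to a power of $q^{1/2}$, the class of a real simple module in $\mathscr C_w$.*

**Corollary 1.4.** *In the cluster algebras of Theorems 1.2 and 1.3, every quantum cluster variable has nonnegative Laurent coefficients in every cluster. The cluster monomials extend to a basis with nonnegative structure constants.*

Davison [Da] proved quantum Laurent positivity for skew-symmetric matrices. Corollary 1.4 gives it for large skew-symmetrizable families. For example, squares of Coxeter elements realize every connected acyclic exchange matrix of infinite type as a principal part.

### 1.3 Outline of the paper

Section 2 fixes conventions, and Section 3 proves Theorem 1.1. The comparison of two quantum tori in Lemma 3.1 is inspired by Yakimov's rigidity theorem [Ya]. The conclusion of Lemma 3.2 is familiar when R-matrices exist [KKKO2, KK].

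In Section 4, we identify the cluster algebra of the quantum twisted $Q$-system with a spherical nil double affine Hecke algebra (nil-DAHA). The raising and lowering operators used there appear for the classical types in [DFK]. The embedding into a quantum torus is a twisted counterpart of Kato's Darboux coordinates [Ka], and the localization argument in Section 4.4 takes its cue from Muller [Mu].

Sections 5 and 6 prove Theorems 1.2 and 1.3, respectively.

## 2 Preliminaries

### 2.1 Quantum cluster algebras

A seed consists of variables $x_1,\dots,x_n$, a skew-symmetric form $L$ on $\mathbb Z^n$, and a column $b_k\in\mathbb Z^n$ for each exchangeable index $k$. We require $L(e_k,b_k)>0$, and $L(e_j,b_k)=0$ for $j\ne k$. The quantum torus $\mathcal T$ of the seed has a basis $x^a$, $a\in\mathbb Z^n$, with $x^ax^b=v^{L(a,b)}x^{a+b}$. Mutation at $k$ replaces $x_k$ by
$$x_k'=x^{-e_k+[b_k]_+}+x^{-e_k+[-b_k]_+}.$$
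Our sign for $b_k$ is opposite to that of [BZ], which changes no cluster variable. We write $\mathcal A\subseteq\mathcal U$ for the cluster algebra and the upper cluster algebra. We use the following results of [BZ, Sections 5 and 7].

- **(Q1)** $\mathcal U$ is the intersection of the tori of any one seed and its neighbours.
- **(Q2)** An element of $\mathcal T$ lies in the torus of the $k$-th neighbour if and only if, for each $l>0$, its part of degree $-l$ in $x_k$ is $(x_k')^l$ times a Laurent polynomial in the $x_j$, $j\neq k$.
- **(Q3)** For an acyclic seed, $\mathcal U$ is generated by the $x_j$, the $x_k'$ and the inverses of the frozen variables.

Condition (Q2) is divisibility by polynomials whose extreme coefficients are units. Hence $\mathcal U$ is the kernel of a map from $\mathcal T$ to a free $\mathbb A$-module. In particular, $\mathcal U/(v-1)\mathcal U$ embeds in $\mathcal T/(v-1)\mathcal T$ and is commutative.

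We grade $\mathcal U$ by $\mathbb Q^n/\sum_k\mathbb Qb_k$. The words *degree* and *homogeneous*, without qualification, refer to this grading, which is independent of the seed. Exponents of the same degree are separated by the functionals $L(e_k,\cdot)$ with $k$ exchangeable.

For a cluster monomial $m=x^c$, the *$m$-weight* of $x^a$ is $L(c,a)$. The decomposition by $m$-weights is the eigenspace decomposition for conjugation by $m$, so it depends only on $m$. Top parts are multiplicative, and so are bottom parts. On each element of $\mathcal T$, conjugation by $m$ satisfies a monic polynomial with unit constant term. Therefore the powers of $m$ form an Ore set in every subalgebra of $\mathcal T$ containing $m$.

### 2.2 Graded rigid categories

Our monoidal abelian categories have a biexact product $*$ and a simple unit. *Graded* means that there is a central invertible object, with class $v$, which acts freely on the isomorphism classes of simple objects. Thus $K_0$ is free over $\mathbb A$ on the simple objects up to shift. The simple objects occurring in the expansion of $u\in K_0$ are its *constituents*. A simple object is *real* if its square is simple.

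In a rigid category, the two adjoints of $M*-$ are given by multiplication by the two duals of $M$. The two duality functors are mutually inverse anti-equivalences. For either dual and any $M\neq0$, the unit is a composition factor of $M*M^\vee$.

## 3 Categorification from rigidity

We keep the assumptions of Theorem 1.1. Let $\varphi$ be the anti-automorphism of $\mathcal U$ given by $[M]\mapsto[M^\vee]$. It inverts $v$. It also negates degrees, since the unit occurs in $S*S^\vee$ for each simple $S$.

We call a cluster variable $x$ *oriented* if, with respect to $x$, the top part of $\varphi(x)$ and the bottom part of $\varphi^{-1}(x)$ both equal $x^{-1}$. We call $x$ *good* if it is oriented and is the class of an object satisfying condition (a). We will show that goodness is preserved by mutation.

### 3.1 The dual of a seed

**Lemma 3.1.** *Let $x_1,\dots,x_n$ be the variables of any seed.*

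*(1) For each $j$, there is a term $\zeta_jx^{g_j}$ which is the top part of $\varphi(x_j)$ with respect to every $x^c$, $c\in\mathbb Z_{>0}^n$.*

*(2) If the top part of $\varphi(x_j)$ with respect to some $x^c$, $c\in\mathbb Z^n_{\ge0}$, is $x_j^{-1}$, then $\zeta_jx^{g_j}=x_j^{-1}$ and $x_j$ is oriented.*

*Proof.* Put $y_j=\varphi(x_j)$ and $y^a=\varphi(x^a)$. The $y^a$ multiply by the same rule as the $x^a$. Since $\varphi(\mathcal U)=\mathcal U$, every element of $\mathcal U$ is a Laurent polynomial in the $y_j$.

Fix $c\in\mathbb Z^n_{\ge0}$, and let $\bar y_j$ be the top part of $y_j$ with respect to $x^c$. The monomials $\bar y^a$, formed in the skew field of fractions, again multiply by the same rule. Those of a given degree are linearly independent, because they have distinct eigenvalues under conjugation by the $\bar y_j$. Hence, if $u=\sum_a\xi_ay^a\in\mathcal U$ is homogeneous, its top part is $\sum\xi_a\bar y^a$, summed over those $a$ for which the weight of $\bar y^a$ is maximal.

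Apply this to $u=x^c$, which is its own top part. It commutes with each $\bar y_j$ up to a power of $v$, so the sum has a single term:
$$x^c=\xi\,\bar y^a. \tag{3.1}$$

Suppose that all coordinates of $c$ are positive. Each $x_j$ is also its own top part, and hence a Laurent polynomial in the $\bar y_l$. By (3.1) and the additivity of Newton polytopes, each $x_j$ is a single term in the $\bar y_l$. Then $\bar y_l$ is homogeneous and commutes with all $x_j$ up to powers of $v$, so it is a single term in the $x_j$.

Thus $L(c,\cdot)$ has a unique maximizer on the Newton polytope of $y_l$ for every rational $c$ in the open positive orthant. The locus where uniqueness fails is a finite union of rational polyhedral cones, so it misses this orthant. By connectedness the maximizer is constant, which proves (1).

By continuity, $g_l$ is also a maximizer for every $c$ in the closed orthant. This gives the first assertion of (2).

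The linear map $G\colon e_l\mapsto g_l$ preserves $L$ and negates degrees, so it is injective. Take $c=e_j$ in (3.1), and pass to top parts for an interior point of the orthant. We obtain $Ga=e_j$, whence $a=-e_j$. Therefore $\bar y_j=\xi x_j^{-1}$, and $\xi=\zeta_j=1$.

Finally, write $x_j=\sum_a\xi_ay^a$. Since $x_j=\bar y_j^{-1}$, the $x_j$-weight of $\bar y^a$ is $-L(e_j,a)$. We have just seen that $y^{-e_j}$ is the only term of this sum maximizing that weight. Applying $\varphi^{-1}$ shows that $x_j^{-1}$ is the bottom part of $\varphi^{-1}(x_j)$. ∎

### 3.2 Weights of simple constituents

**Lemma 3.2.** *Let $x$ be a good variable, and let $S$ be a constituent of $u\in\mathcal U$. Then every $x$-weight of $[S]$ lies between the smallest and the largest $x$-weight of $u$.*

*Proof.* Let $x=[X]$. Call a simple object $T$ *stable* if $X^l*T$ is simple for all $l\geq0$. For any object $M$, the length of $X^l*M$ is nondecreasing and bounded. So for large $l$, all composition factors of $X^l*M$ are stable.

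If $T$ is stable, then $[T*X]$ and $[X*T]$ agree modulo $v-1$. Hence $T*X$ is a shift of $X*T$, and $[T]$ has a single $x$-weight. It follows that for any object $M$ and large $l$, each weight component of $x^l[M]$ is a sum of classes of simple objects. In particular, weights cannot cancel between the composition factors of $M$.

Let $S$ be simple and let $l$ be large. If $X^\vee*-$ is right adjoint to $X*-$, choose a simple quotient $H$ of $X^l*S$. Otherwise choose a simple subobject $H$. In either case $H$ is stable, and by adjunction $S$ is a composition factor of
$$M=(X^\vee)^l*H.$$

Since $x$ is oriented, the top part of $[M]$ is $x^{-l}[H]$. Multiplied by a large power of $x$, this is the class of a single simple object. Hence exactly one composition factor of $M$ has the weight of $[H]$ among its weights. The object $S$ has this weight, since $H$ occurs in $X^l*S$. We conclude that $S$ is determined by $H$, and that the top part of $[S]$ is $x^{-l}[H]$.

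The top parts of simple classes, taken up to shift, are therefore linearly independent over $\mathbb A$. So the largest weight of $u$ is the largest weight of any of its constituents. The other dual gives the same statement for the smallest weight. ∎

### 3.3 Mutation

**Lemma 3.3.** *Suppose that all exchangeable variables of a seed are good. Then the cluster monomials of this seed and of its neighbours are classes of simple objects. In each of these seeds, the class of every object has nonnegative Laurent coefficients.*

*Proof.* Let $u$ be a cluster monomial of the given seed or of its $k$-th neighbour, containing $x_k'$ to the power $l\ge0$. In the given seed, the Newton polytope of $u$ is a segment $a+[0,l]b_k$.

A constituent $S$ of $u$ has the same degree as $u$. By Lemma 3.2, applied to every exchangeable variable, the exponents of $[S]$ lie on this segment. If $l>0$, they all have $k$-th coordinate $-l$, so $[S]$ is divisible by $(x_k')^l$ by (Q2). For any $l$, comparing Newton polytopes gives $[S]\in\mathbb Au$. Thus $u$ has only one constituent, and $u=\pm[S]$ after shifting $S$.

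If $l=0$, then $u$ is the class of an object, so the sign is positive. Now multiply the class of any object by a large cluster monomial. The result is the class of an object and also a combination of cluster monomials, which are distinct simple classes. Its coefficients are therefore nonnegative.

This positivity fixes the sign for $l>0$ as well. The same argument then gives positivity in the neighbouring seed. ∎

**Lemma 3.4.** *Under the assumptions of Lemma 3.3, the variable $x_k'$ is good.*

*Proof.* Write $x=x_k$ and $x'=x_k'=[X']$. By positivity in the new seed, the length of $(X')^l*S$ is at most the sum of the Laurent coefficients of $[S]$ at $v=1$. This proves (a).

Write $xx'=M_1+M_2$, where $M_1$ and $M_2$ are terms in the $x_j$, $j\ne k$, and $M_1$ has the larger $x$-weight. Since $xx'$ commutes with $M_1M_2^{-1}$, the term $M_1$ has the smaller $x'$-weight.

Consider the part of $\varphi(x)$ supported on the line $-e_k+\mathbb Qb_k$. It is a joint eigencomponent for conjugation by the $x_j$, $j\neq k$, so it lies in both tori. By (Q2), it equals $x'p$ for a Laurent polynomial $p$ in these $x_j$. With respect to $x$, its top part is $x^{-1}$, while that of $x'$ is $x^{-1}M_1$. Hence $M_1^{-1}$ occurs in $p$. So $x'M_1^{-1}$ occurs in the expansion of $\varphi(x)$ in the new seed.

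Let $m$ be the product of all variables of the new seed, and take top parts with respect to $m$. By Lemma 3.1, the top part of $\varphi(x_j)$ is $x_j^{-1}$ for $j\ne k$. The top part of
$$\varphi(x')\varphi(x)=\varphi(M_1)+\varphi(M_2)$$
is therefore a unit times $M_1^{-1}$. It follows that the top part of $\varphi(x')$ is a single term with unit coefficient. By the previous paragraph, its $m$-weight is at most that of $(x')^{-1}$.

On the other hand, the unit object occurs in $X'*(X')^\vee$. By positivity, $(x')^{-1}$ occurs in $\varphi(x')$ with a coefficient in $1+\mathbb Z_{\ge0}[v^{\pm1}]$. So the top part is exactly $(x')^{-1}$, and $x'$ is oriented by Lemma 3.1(2). ∎

### 3.4 Proof of Theorem 1.1

The initial exchangeable variables are good by (a), (b) and Lemma 3.1(2). By Lemma 3.4 and induction, so are all exch004 variables of all seeds. Lemma 3.3 now gives simplicity and positivity. The square of a cluster monomial is a cluster monomial, so these simple objects are real. ∎

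## 4 Quantum twisted $Q$-systems and the spherical nil-DAHA

We allow $\kappa=1$ in this section, since it is needed for an induction on the rank.

### 4.1 The nil-DAHA

Let $\Phi$ be the root system of $\mathbf G^\sigma$, with weight lattice $P$, Weyl group $W$ and longest element $w_0$. Normalize the invariant form so that short roots have square length $2$. Put $d_i=(\alpha_i,\alpha_i)/2$ and $\lambda^*=-w_0\lambda$, and write $\omega_i^*=\omega_{i^*}$.

The real roots of type $X_m^{(\kappa)}$ are $\alpha+n\frac{(\alpha,\alpha)}2\delta$, with $\alpha\in\Phi$ and $n\in\mathbb Z$. The extended affine Weyl group is $W\ltimes P$, and $t_\lambda\mu=\mu-(\lambda,\mu)\delta$. We denote the affine fundamental weights by $\Lambda_j$, $j\in I\cup\{0\}$.

Put $q=v^{2N}$ with $N$ sufficiently divisible. In this section we adjoin $\sqrt{-1}$ to $\mathbb A$, and write $\mathbb K$ for its field of fractions. Let $R=\mathbb A[P]$, with basis $z^\mu$, and set $z^\delta=q$. The Demazure operators $T_j=(1-z^{\alpha_j})^{-1}(1-z^{\alpha_j}s_j)$ are idempotent and satisfy
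$$T_jz^\Lambda=z^{s_j\Lambda}T_j+\frac{z^\Lambda-z^{s_j\Lambda}}{1-z^{\alpha_j}}. \tag{4.1}$$
They define operators $T_w$ for $w\in W\ltimes P$. Put
$$\mathcal H_0=\bigoplus_w\mathbb AT_w,\qquad \mathcal H=\bigoplus_wRT_w,\qquad \mathbf e=T_{w_0},\qquad \mathcal K=\mathbf e\mathcal H\mathbf e.$$
The algebra $\mathcal K$ acts faithfully on $R^W$. It is graded by $P/\mathbb Z\Phi$, and we call the graded pieces *components*. The formula $\gamma(h)=z^{\Lambda_0}hz^{-\Lambda_0}$ defines an automorphism of $\mathcal H$ and of $\mathcal K$.

The elements $O_\nu=T_{t_{-\nu}}\mathbf e$, $\nu\in P$, form an $R$-basis of $\mathcal H\mathbf e$. Each $T_jO_\nu$ is either $O_\nu$ or a basis element of greater length. For $j\in I$, the first case occurs exactly when $(\nu,\alpha_j)\ge0$.

Let $\lambda,\eta$ be dominant, and let $w$ be minimal in $wW_\lambda$, where $W_\lambda$ is the stabilizer of $\lambda$. The length formulas of [Mac, Section 2.4] give
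$$D_\lambda:=O_\lambda=\mathbf eT_{t_{\lambda^*}}\in\mathcal K,\qquad O_{w\lambda}D_\eta=O_{w(\lambda+\eta)}. \tag{4.2}$$
So the $D_i=D_{\omega_i}$ generate a polynomial ring $\mathbb A[D]$. All but finitely many $O_\nu$ are of the form $O_{\nu'}D_i$. Hence $\mathcal H_0\mathbf e$ is a finitely generated right $\mathbb A[D]$-module. Symmetrically, $\mathbf e\mathcal H_0$ is a finitely generated left $\mathbb A[D]$-module.

We use the standard geometric interpretation [KoK, Ku], [FT, Section 3]. The module $\mathcal H\mathbf e$ is the torus-equivariant $K$-group of $\mathrm{Gr}$. The $O_\nu$ are the classes of the structure sheaves of Schubert varieties, and $\gamma$ is the twist by $\mathcal O(1)$. The algebra $\mathcal K$ is the convolution $K$-ring of $\mathrm{Gr}$, and it acts on $R^W$ by Euler characteristics.

Fix an injective additive map $\mathrm{ht}\colon P\to\mathbb R$ that is positive on the simple roots. For $0\neq u=\sum f_\nu O_\nu\in\mathcal K$, let $\lambda$ be the highest $\nu$ with $f_\nu\ne0$. We call $(f_\lambda,\lambda)$ the *leading term* of $u$.

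**Lemma 4.1.** *The leading terms are exactly the pairs $(f,\lambda)$ with $\lambda$ dominant and $0\ne f\in R^{W_\lambda}$. They multiply by the rule $(f,\lambda)(f',\lambda')=(f\,t_{-\lambda}(f'),\lambda+\lambda')$.*

*Proof.* Write $u$ as a difference operator $\sum g_\nu t_{-\nu}$ on $R^W$. Then $g_{w\nu}=wg_\nu$. By triangularity in the Bruhat order, the highest $\nu$ with $g_\nu\neq0$ is dominant and equals $\lambda$. Moreover $g_\lambda=f_\lambda c_\lambda$, where $c_\lambda$ is the corresponding coefficient of $D_\lambda$. This gives the invariance of $f_\lambda$ and, with (4.2), the product rule.

Conversely, for $f\in R^{W_\lambda}$, the element $T_{t_{-\lambda}}f\mathbf e$ is fixed by all $T_i$, $i\in I$. So it lies in $\mathcal K$, and its leading term is $(t_{-\lambda}f,\lambda)$. ∎

### 4.2 Raising and lowering operators

For a real root $\beta$, put $G_\beta=(1-z^\beta)^{-1}(s_\beta-z^\beta)$. Then $T_w=G_{\beta_1}\cdots G_{\beta_l}w$, where the $\beta_a$ are the positive roots made negative by $w^{-1}$.

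For dominant $\mu$, let $R_\mu$ be the span of the $z^\eta$ with $\eta$ in the convex hull of $W\mu$. Summing a geometric series shows that $G_\beta$ preserves $R_\mu$. If the finite part of $\beta$ is positive, then $G_\beta$ also leaves the coefficient of $z^\mu$ unchanged. This applies to all the factors of $T_w$ when $w=t_{-\lambda}$ with $\lambda$ dominant, and when $w=s_it_{-\omega_i}$.

Hence $D_\lambda$ is triangular on $R^W$, with diagonal entries $q^{(\lambda,\mu)}$. Over $\mathbb K$, there is a joint eigenbasis $\Pi_\mu=z^\mu+(\text{lower terms})$, consisting of the $q$-Whittaker polynomials.

Let $\Delta=\prod(1-z^{-\beta})$, the product being over the positive real roots. Let $\langle f,g\rangle$ be the constant term of $fg\Delta$, a series in $q^{-1}$. Since $\Delta/(1-z^{-\alpha_j})$ is $s_j$-invariant, $T_j$ is self-adjoint. So adjoints are given by $(z^\mu)^\dagger=z^\mu$ and $T_w^\dagger=T_{w^{-1}}$.

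It follows that $D_\lambda^\dagger=D_{\lambda^*}$, and a check on generators using (4.1) gives $\gamma(h)^\dagger=\gamma^{-1}(h^\dagger)$. Thus $\langle\Pi_\mu,\Pi_\nu\rangle=0$ unless $\nu=\mu^*$. The remaining pairings are nonzero, because at $q^{-1}=0$ the form is the usual pairing of characters.

Define
$$E_i=z^{-\omega_i}(O_{\omega_i}-O_{s_i\omega_i}),\qquad F_i=T_{t_{-\omega_i}}z^{\omega_i}\mathbf e.$$

**Proposition 4.2.** *The elements $E_i$ and $F_i$ lie in $\mathcal K$, and $E_i^\dagger=F_{i^*}$. Moreover,*
$$E_i\Pi_\mu=\big(q^{(\omega_i,\mu)}-q^{(s_i\omega_i,\mu)}\big)\Pi_{\mu-\omega_i},\qquad F_i\Pi_\mu=q^{(\omega_i,\mu+\omega_i)}\Pi_{\mu+\omega_i},$$
$$\gamma^{-1}(D_i)=q^{-(\omega_i,\omega_i)/2}E_i,\qquad \gamma(D_i)=q^{-(\omega_i,\omega_i)/2}F_i.$$

*Proof.* We saw in Lemma 4.1 that $F_i\in\mathcal K$. We have $E_i=z^{-\omega_i}(T_i-1)O_{s_i\omega_i}$, which is $s_i$-invariant by the formula for $T_i$. It is $s_j$-invariant for $j\ne i$, since $(s_i\omega_i,\alpha_j)\ge0$. So $E_i\in\mathcal K$. Next,
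$$E_i^\dagger=\mathbf e\,(T_{t_{\omega_i}}-T_{t_{\omega_i}s_i})z^{-\omega_i}\mathbf e=T_{t_{-\omega_{i^*}}}(T_{w_0}-T_{w_0s_i})z^{-\omega_i}\mathbf e.$$
The Demazure module for $w_0s_i$ has codimension one in $V(\omega_i)$. The Demazure character formula therefore gives $(T_{w_0}-T_{w_0s_i})z^{-\omega_i}\mathbf e=z^{\omega_{i^*}}\mathbf e$, and so $E_i^\dagger=F_{i^*}$.

By the properties of the $G_\beta$, the polynomial $E_i\Pi_\mu$ involves only weights $\le\mu-\omega_i$, and $F_i\Pi_\mu$ only weights $\le\mu+\omega_i$. The coefficients at these two weights are the stated ones. Adjointness and orthogonality give the reverse inequalities for the $\Pi_\nu$ that occur. This proves the first two formulas.

The variety $\overline{\mathrm{Gr}}^{\omega_i}$ is normal, and its only Schubert divisor is the one indexed by $s_i\omega_i$. The extremal section of $\mathcal O(1)$ vanishes there to order $\langle\omega_i,\alpha_i^\vee\rangle=1$. Hence $\mathcal O(-1)$ is the ideal sheaf of this divisor, up to a character. Comparing leading terms gives the formula for $\gamma^{-1}(D_i)$. The last formula follows by taking adjoints. ∎

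### 4.3 The upper cluster algebra

Let $\mathcal T$ be the quantum torus with basis $Z^{(\lambda,\mu)}$, $\lambda,\mu\in P$. It acts on $\bigoplus_{\nu\in P}\mathbb K\Pi_\nu$ by
$$Z^{(\lambda,\mu)}\Pi_\nu=q^{(\lambda,\nu)+(\lambda,\mu)/2}\Pi_{\nu+\mu},$$
where the $\Pi_\nu$ with $\nu$ not dominant are formal symbols. Proposition 4.2 realizes $D_i,E_i,F_i$ in $\mathcal T$. The $D_i$ and $F_i$ are invertible there, and generate $\mathcal T$ together with their inverses. For $f\in R$, let $\hat f$ be its image under $z^\mu\mapsto Z^{(0,\mu)}$.

**Proposition 4.3.** *The algebra $\mathcal K$ embeds in the subalgebra of $\mathcal T$ generated by the $D_i^{\pm1},E_i,F_i$. If $u$ has leading term $(f,\lambda)$, then $\hat fZ^{(\lambda,0)}$ is the sum of the terms of $u$ whose first exponent is highest.*

*Proof.* We work in one component, and at first over $\mathbb K$. An operator has *shift* $\mu$ if it sends each $\Pi_\nu$ to a multiple of $\Pi_{\nu+\mu}$. Put $\mu_i=\langle\mu,\alpha_i^\vee\rangle$.

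Suppose that an element of $\mathcal T$ has shift $\mu$, has first exponents in one coset of $\mathbb Z\Phi$, and preserves the span of the dominant $\Pi_\nu$. Its coefficient is a monomial times a Laurent polynomial in the $q^{(\alpha_i,\nu)}$. This polynomial vanishes for $0\le\nu_i<-\mu_i$. So the element lies in
$$\mathbb K[D^{\pm1}]\prod_{\mu_i<0}E_i^{-\mu_i}\prod_{\mu_i>0}F_i^{\mu_i}. \tag{4.3}$$

Let $u=\sum f_\nu O_\nu\in\mathcal K$. The $O_\nu$ preserve each $R_\mu$, so the shifts occurring in $u$ are bounded above. Applying this to $u^\dagger$ bounds them below. Hence $u$ is a finite sum of operators $u_\mu$ of shift $\mu$.

Choose a dominant $\xi$ separating these $\mu$. For large $l$, a suitable linear combination of the $D_\xi^auD_\xi^{l-a}$ equals $u_\mu D_\xi^l$. We may therefore assume that $u$ has a single shift $\mu$.

- If $\mu=0$, then $u$ commutes with all $D_i$. By Lemma 4.1, its leading coefficient is constant. By induction on the leading term, $u\in\mathbb K[D]$.
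- If $-\mu$ is dominant, then $\prod_iF_i^{-\mu_i}u$ has shift $0$. So $u$ is given by an element of $\mathcal T_{\mathbb K}$, which has the form (4.3).
- If $\mu$ is dominant, then $u\in\mathbb K[D^{\pm1}]\prod_iF_i^{\mu_i}$, by taking adjoints in the previous case.
- In general, left multiplication by a monomial in the $F_i$ makes the shift dominant. So $u\in\mathcal T_{\mathbb K}$, and (4.3) applies.

For arbitrary $u\in\mathcal K$, some monomial multiple of $u$ is thus a $\mathbb K$-combination of monomials in the $D_i$ and $F_i$. These monomials lie in $\mathcal K$ and have independent leading terms. This proves the statement on leading terms. Subtracting leading terms successively shows that the coefficients lie in $\mathbb A$. The divisions in (4.3) are by polynomials with unit extreme coefficients, so they also hold over $\mathbb A$. ∎

We now normalize by setting
$$\epsilon(\lambda)=\sqrt{-1}^{\,\langle\lambda,2\rho^\vee\rangle}q^{(\lambda,\rho)/2},\qquad x^{(\lambda,\mu)}=\epsilon(\lambda)Z^{(\lambda,\mu)},\qquad Q_{i,k}=\epsilon(\omega_i)\gamma^k(D_i).$$
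Then $x^ax^b=v^{L(a,b)}x^{a+b}$, where $L\big((\lambda,\mu),(\lambda',\mu')\big)=N\big((\lambda,\mu')-(\lambda',\mu)\big)$. Proposition 4.2 gives
$$Q_{i,0}=x^{(\omega_i,0)},\qquad Q_{i,1}=x^{(\omega_i,\omega_i)},\qquad Q_{i,-1}=x^{(\omega_i,-\omega_i)}+x^{(\omega_i-\alpha_i,-\omega_i)}.$$
Multiplying the last two and applying $\gamma^k$, we obtain
$$q^{(\omega_i,\omega_i)}Q_{i,k+1}Q_{i,k-1}=Q_{i,k}^2+q^{d_i/2}\prod_{j\sim i}Q_{j,k}^{-C_{ji}}, \tag{4.4}$$
where $j\sim i$ means $C_{ji}<0$. For the unnormalized elements $\gamma^k(D_i)$, this is the quantum twisted $Q$-system of [Lin, Section 4.1], with $q$ inverted.

We take the $Q_{i,0}$ and $Q_{i,1}$ as the initial cluster, with columns $(\alpha_i,\alpha_i)$ and $(-\alpha_i,0)$ respectively. These columns are compatible with $L$ and form the matrix $B$. Mutation at $Q_{i,1}$ gives $Q_{i,-1}$, and mutation at $Q_{i,0}$ gives $Q_{i,2}$. Mutating all the $Q_{i,1}$ gives the image of the initial seed under $\gamma^{-1}$. Hence $\gamma$ permutes the seeds and preserves $\mathcal A$.

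**Theorem 4.4.** *We have $\mathcal K=\mathcal U$.*

*Proof.* By Proposition 4.3, $\mathcal K$ is Laurent in every cluster consisting of all the $Q_{j,0}$ and one of $Q_{j,\pm1}$ for each $j$. These clusters and their images under $\gamma$ include the initial cluster and all its neighbours. So $\mathcal K\subseteq\mathcal U$ by (Q1).

Conversely, let $u\in\mathcal U$ have highest part $\hat fZ^{(\lambda,0)}$. Fix $i$, and freeze all initial variables except $Q_{i,0}$ and $Q_{i,1}$. The resulting seed is acyclic, and $Q_{i,-1},\dots,Q_{i,2}$ lie in $\mathcal K$. By (Q3), there is a monomial $m$ in the $D_j,F_j$, $j\ne i$, with $mu\in\mathcal K$.

Lemma 4.1 now shows that $\lambda_i\ge0$, and that $f$ is $s_i$-invariant if $\lambda_i=0$. This holds for every $i$, so $(f,\lambda)$ is the leading term of an element of $\mathcal K$. We subtract that element and repeat. The process stops, since only finitely many dominant weights are lower than $\lambda$. ∎

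### 4.4 Equality with the cluster algebra

**Lemma 4.5.** *Let $k$ exceed the level of $\hat\rho=\sum_j\Lambda_j$. Then $\mathcal K$ is finitely generated as a bimodule, with the polynomial ring in the $Q_{i,k}$ acting on the left and $\mathbb A[D]$ acting on the right.*

*Proof.* Put $\mathcal M=\mathcal H_0\mathbf e$. Let $\Lambda$ be an affine weight of level $k$ with $\langle\Lambda,\alpha_j^\vee\rangle=-l<0$. For $h\in\mathcal M$, equation (4.1) gives
$$T_jz^{-\Lambda-l\alpha_j}T_jh=\sum_{a=0}^{l}z^{-\Lambda-a\alpha_j}T_jh,$$
$$T_jz^{-\Lambda-(l+1)\alpha_j}(1-T_j)h=\sum_{a=0}^{l+1}z^{-\Lambda-a\alpha_j}(1-T_j)h.$$
Hence
$$z^{-\Lambda}\mathcal M\subseteq\sum_{a=1}^{l+1}\mathcal H_0z^{-\Lambda-a\alpha_j}\mathcal M.$$

The weights $\Lambda+a\alpha_j-\hat\rho$ lie on the segment from $\Lambda-\hat\rho$ to $s_j(\Lambda-\hat\rho)$. Since $\Lambda-\hat\rho$ has positive level, it is an extremal weight of an integrable highest weight module. Repeating the step produces successively higher weights of that module, so the process terminates.

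It follows that $z^{-k\Lambda_0}\mathcal H\mathbf e=\sum\mathcal H_0z^{-\Lambda}\mathcal M$. Here $\Lambda$ runs over the dominant weights of level $k$, of which there are finitely many modulo $\delta$. Multiplying by $\mathbf ez^{k\Lambda_0}$ gives
$$\mathcal K=\sum_\Lambda\gamma^k(\mathbf e\mathcal H_0)\,z^{k\Lambda_0-\Lambda}\,\mathcal H_0\mathbf e.$$
The lemma follows from the finiteness statements after (4.2). ∎

**Lemma 4.6.** *If every $Q_{i,k}$ acts locally nilpotently on a left $\mathcal K$-module $V$, then $V=0$.*

*Proof.* Suppose that $V\neq0$, and choose $0\ne u\in V$ killed by all $D_i$. In $\widetilde V=\mathcal H\mathbf e\otimes_{\mathcal K}V$, only finitely many $O_\nu u$ are nonzero. Let $u'=O_\nu u$ be a nonzero one with $O_\nu$ of maximal length. Then $T_ju'\in\{u',0\}$ for every $j\in I\cup\{0\}$.

Let $\Lambda$ be the sum of those $\Lambda_j$ for which $T_ju'=0$, and let $k$ be its level. By (4.1), the nonzero vector $z^{k\Lambda_0-\Lambda}u'$ is fixed by every $\gamma^k(T_j)$. It therefore lies in $\mathbf e\widetilde V=V$, and is fixed by $\gamma^k(D_\lambda)$ for every dominant $\lambda\in\mathbb Z\Phi$. This contradicts local nilpotence. ∎

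**Theorem 4.7.** *We have $\mathcal A=\mathcal U$.*

*Proof.* We use induction on the rank. The statement is unaffected by adjoining roots of $v$.

*Step 1: for every $i$, the algebras $\mathcal A$ and $\mathcal U$ agree after inverting $D_i$ and $F_i$.*

Freeze these two variables, and put $J=I\setminus\{i\}$. The principal part is now the matrix $B_J$ built from the Cartan submatrix of $J$.

By induction, the theorem holds for each connected component of $J$. It then holds for $B_J$, since the upper cluster algebra of a direct sum is the tensor product of the upper cluster algebras. Indeed, each factor is free over $\mathbb A$ by Theorem 4.4, and is the kernel of a map from its torus to a free module.

To restore the frozen variables, let $p$ be the orthogonal projection onto the span of the $\alpha_j$, $j\in J$, applied to both exponents. It maps $P\oplus P$ onto the exponent lattice for $B_J$, and its kernel consists of the frozen exponents. The map $x^a\mapsto x^{p(a)}\otimes x^{a-p(a)}$ is an embedding of quantum tori. It sends each cluster variable to a cluster variable for $B_J$ tensored with a monomial.

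Grade both sides by exponents modulo the columns indexed by $J$. On each graded piece, the embedding identifies the two cluster algebras, and likewise the two upper cluster algebras. This proves Step 1.

*Step 2: the two algebras agree after inverting any single $Q_{i,k}$.*

By $\gamma$-invariance, we may take $k=0$. We show, by descending induction on the nonempty subset $I'\subseteq I$, that it suffices to invert the $D_j$ with $j\in I'$. For $I'=I$, this is Proposition 4.3.

Otherwise, choose $i\in I'$ with a neighbour outside $I'$. Let $\mathfrak a\subseteq\mathbb A[D]$ be the annihilator of an element of the left module $\mathcal U/\mathcal A$. By Step 1, $\mathfrak a$ contains $D_i^aE_i^lF_i^l$ for some $a$ and $l$. By (4.4), $E_i^lF_i^l$ is a product of factors of the form
$$(\text{unit})\,D_i^2+(\text{unit})\prod_{j\sim i}D_j^{-C_{ji}}.$$
By the induction hypothesis, $\mathfrak a$ also contains a monomial in the $D_j$ with $j\in I'$ or $j\sim i$.

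Now invert the $D_j$ with $j\in I'$. Then $\prod_{j\sim i}D_j$ is nilpotent modulo $\mathfrak a$, so each of the factors above is a unit modulo $\mathfrak a$. Hence $\mathfrak a$ becomes the unit ideal, which proves Step 2.

*Step 3: conclusion.*

By Step 2, every $Q_{i,k}$ acts locally nilpotently on $\mathcal U/\mathcal A$, on both sides. By Lemma 4.5, $\mathcal U/\mathcal A$ is therefore a finitely generated $\mathbb A$-module. So there are integers $l_{i,k}$ with
$$\mathcal I:=\sum_{i,k}\mathcal U\,Q_{i,k}^{\,l_{i,k}}\subseteq\mathcal A.$$
By the Ore property, every $Q_{i,k}$ acts locally nilpotently on the left module $\mathcal U/\mathcal I$. Lemma 4.6 gives $\mathcal I=\mathcal U$, and so $\mathcal A=\mathcal U$. ∎

## 5 The twisted coherent Satake category

### 5.1 Convolution and duals

The properties of $\mathcal P$ that we need are established for split groups in [BFM] and [CW, Sections 2 and 3]. Their proofs do not involve the Beilinson–Drinfeld Grassmannian, and we recall why they apply here. Convolution is formed using the twisted loop group extended by the elements of length zero, as in [FT, Section 3].

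The orbit $\mathrm{Gr}^\lambda$ has dimension $\ell(\lambda)=\langle\lambda,2\rho^\vee\rangle$, whose parity is constant on each component of $\mathrm{Gr}$. By [AB], the middle perversity therefore defines a heart $\mathcal P$ of finite length. As usual, half-integer degrees are used on the odd components.

Schubert varieties are Cohen–Macaulay [Ku, Theorem 8.2.2]. So $\mathcal O_{\overline{\mathrm{Gr}}^\lambda}[\ell(\lambda)/2]$ satisfies the strict support and cosupport conditions along the boundary, and is simple.

The cohomology sheaf in degree $a$ of an object of $\mathcal P$ is supported on orbits of dimension at most $-2a$. The convolution maps are stratified semismall (see [Zh]), and higher direct images vanish above the fibre dimension. Hence convolution is right $t$-exact. Serre duality $\mathbb D$ preserves $\mathcal P$ and commutes with convolution, so convolution is $t$-exact.

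Let $\mathcal F\mapsto\mathcal F^*$ be induced by inversion in the loop group. A sheaf $\mathcal F$ defines an invariant kernel $\widetilde{\mathcal F}$ on $\mathrm{Gr}\times\mathrm{Gr}$, with $M*\mathcal F=p_{2*}(p_1^*M\otimes\widetilde{\mathcal F})$. This kernel is a locally constant family over each factor, with fibres $\mathcal F$ and $\mathcal F^*$ respectively. Grothendieck duality for $p_2$ gives
$$\operatorname{Hom}(M*\mathcal F,M')\cong\operatorname{Hom}(M,M'*\mathbb D(\mathcal F^*)),$$
compatibly with convolution on the left. Thus $\mathcal P$ is rigid, and $\mathcal F^\vee=\mathbb D(\mathcal F^*)$ is one of its duality functors. The twist by $\mathcal O(1)$ is a monoidal autoequivalence.

### 5.2 Proof of Theorem 1.2

Assign the scalar $\sqrt{-1}$ to the shift $[1/2]$. Then $K_0(\mathcal P)$ is the intersection of $\mathcal K$ with the $\mathbb Z[v^{\pm1}]$-span of the $x^{(\lambda,\mu)}$. By Theorems 4.4 and 4.7, $K_0(\mathcal P)=\mathcal U=\mathcal A$ over $\mathbb Z[v^{\pm1}]$.

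Each $Q_{i,k}$ is the class of a shift of $\mathcal O_{\overline{\mathrm{Gr}}^{\omega_i}}(k)$, and all monomials in the $Q_{i,0}$ are simple classes. Since $B$ is invertible, every element is homogeneous. It remains to check (a) and (b) of Theorem 1.1. Twisting by $\mathcal O(1)$, it suffices to do so for $Q_{i,0}=[X_i]$.

For (a), consider a monomial in the initial cluster of total degree $l$ in the $Q_{j,1}$. Multiply it by the corresponding monomial in the $Q_{j,-1}$. By (4.4), the product is a sum of $2^l$ shifted monomials in the $Q_{j,0}$, which are simple classes. So the original monomial is the class of an object of length at most $2^l$, whatever its exponents in the $Q_{j,0}$.

Now let $S$ be simple, and choose an initial cluster monomial $m$ such that $m[S]$ is a polynomial in the initial cluster. The length of $X_i^n*S$ is at most the length of an object with class $Q_{i,0}^n\,m[S]$. Length is a linear functional on $K_0(\mathcal P)$, so the previous estimate bounds it independently of $n$.

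For (b), inversion takes the structure sheaf of $\overline{\mathrm{Gr}}^{\omega_i}$ to that of $\overline{\mathrm{Gr}}^{\omega_{i^*}}$. By Serre duality, $[X_i^\vee]$ acts on $R^W$ by
$$f\mapsto\epsilon(\omega_i)^{-1}\,\overline{D_{i^*}\bar f},$$
where the bar inverts $q$ and all $z^\mu$. This operator is triangular for the dominance order, with diagonal entries $\epsilon(\omega_i)^{-1}q^{-(\omega_i,\mu)}$.

So in $\mathcal T$ it equals $Q_{i,0}^{-1}$ plus terms of shift $\mu<0$. With respect to $\prod_jQ_{j,0}$, such a term has weight $N(\rho,\mu)<0$. This proves (b), and Theorem 1.1 applies. ∎

## 6 Quiver Hecke algebras of symmetrizable type

### 6.1 The localized category

Fix a reduced word for $w$, and adjoin a formal grading shift $q^{1/2}$. We use the following results, all of which hold in arbitrary symmetrizable type.

1. The ring $K_0(\mathscr C_w)$ is the integral form of $A_q(\mathfrak n(w))$ [KKOP1]. This is a quantum cluster algebra equal to its upper cluster algebra, both before and after inverting the frozen variables. Its initial cluster consists of normalized quantum minors [GY].

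2. These minors are the classes of determinantial modules $X_j$, which are real, simple and pairwise commuting, and which admit affinizations [KKOP1, KKOP2].

3. There is a localization $\widetilde{\mathscr C}_w$ in which the frozen $X_j$ are invertible, and whose Grothendieck ring is the localization of $K_0(\mathscr C_w)$. The localization functor is exact and sends distinct simple modules to distinct simple objects. Every simple object is a simple module times the inverse of a frozen monomial [KKOP2]. The category $\widetilde{\mathscr C}_w$ is rigid [KKOP2, KKOP3].

4. Let $X$ be a real simple module with an affinization. For each module $M\ne0$, the leading coefficient of the R-matrix is a nonzero map
$$\mathbf r_M\colon X\circ M\to q^{-\Lambda(X,M)}M\circ X.$$
The integer $\Lambda(X,\cdot)$ does not increase on passing to subquotients. It is unchanged on a submodule or quotient exactly when the map induced there by $\mathbf r_M$ is nonzero. Up to a scalar, $\mathbf r_{X\circ M}=X\circ\mathbf r_M$, and $\Lambda(X,X\circ M)=\Lambda(X,M)$. For simple $S$, the image of $\mathbf r_S$ is the simple head of $X\circ S$. See [KP] and [KKOP2].

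Fact 4 will be used only for the initial cluster.

### 6.2 Proof of Theorem 1.3

We apply Theorem 1.1 to $\widetilde{\mathscr C}_w$.

Simple modules are homogeneous for the root lattice grading. The weights of the initial variables span a space whose dimension is the number of frozen variables. So the kernel of the weight map is the rational span of the columns $b_k$, and simple classes are homogeneous in our sense.

By fact 2, the initial cluster monomials are simple. Positivity in the initial seed and condition (a) follow as in Lemmas 3.3 and 3.4.

To check (b), let $X=X_j$, with class $x$, and take the dual for which there is an evaluation map $X\circ X^\vee\to\mathbf 1$. By fact 3, we can write $X^\vee=S\circ F^{-1}$, with $S$ a simple module and $F$ a frozen monomial. After enlarging $F$, the evaluation comes from a surjection $X\circ S\to F$ in $\mathscr C_w$. Its kernel $K$ is the kernel of $\mathbf r_S$.

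We argue as in [KKKO2, Section 4]. The map $\mathbf r_{X\circ S}=X\circ\mathbf r_S$ kills $X\circ K$. So every composition factor $T$ of $K$ satisfies $\Lambda(X,T)<\Lambda(X,S)$.

The image of $\mathbf r_{X\circ S}$ is not contained in $K\circ X$. Otherwise, by [KKKO1, Lemma 3.1], there would be a submodule $S'\subseteq S$ with $\operatorname{im}\mathbf r_S\subseteq S'\circ X$ and $X\circ S'\subseteq K$. This is impossible, since $S$ is simple and $K\ne X\circ S$. Hence $\Lambda(X,F)=\Lambda(X,S)$.

For large $n$, the composition factors $T'$ of $X^n\circ K$ commute with $X$. They satisfy
$$x[T']=q^{-\Lambda(X,T')}[T']x,\qquad \Lambda(X,T')<\Lambda(X,F).$$
So $x[X^\vee]$ equals $1$ plus eigenvectors for conjugation by $x$ whose eigenvalues are positive powers of $q$. Taking $v=q^{-1/2}$, and changing the signs of $L$ and of the $b_k$ accordingly, we obtain (b).

By Theorem 1.1, every cluster monomial is the class of a real simple object of $\widetilde{\mathscr C}_w$. A cluster monomial of $A_q(\mathfrak n(w))$ lies in $K_0(\mathscr C_w)$, so by fact 3 it is the class of a real simple module. ∎

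*Proof of Corollary 1.4.* Laurent positivity is the last assertion of Theorem 1.1, applied to $\mathcal P$ and to $\widetilde{\mathscr C}_w$. The classes of simple objects give the required basis. ∎
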